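\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{claim}[theo]{Claim}
\newtheorem{facts}[theo]{Facts}
\numberwithin{equation}{section}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\Wd}{{\textstyle\bigwedge}}

\title[The Peskine--Zak conjecture for zero loci]
{On the Peskine--Zak conjecture for zero loci of vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\PP^N$ be a smooth variety of dimension $n$ and codimension $c$
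which is the zero locus of a section of a vector bundle of rank $c$. We prove
that $H^i(\cI_X(k))=0$ for $k\ge 0$ and $1\le i\le n-(k+1)(c-1)$. This gives,
for zero loci of any codimension, the vanishing conjectured by Peskine and Zak,
and in particular $k$-normality for $n>(k+1)(c-1)$. In this range we also
describe the equations of degree $\le k$ of $X$ and the variety swept out by its
$(k+1)$-secant lines. The results hold whenever the normal bundle extends to the
first infinitesimal neighbourhood of $X$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^N$ be a smooth irreducible complex variety of dimension $n$ and
codimension $c\ge2$, and put $e=c-1$. Recall that $X$ is $k$-normal if
$H^1(\cI_X(k))=0$. By Barth's theorem \cite{Ba}, $H^i(\cI_X)=0$ for
$1\le i\le n-e$, and by Zak's theorem \cite{Z}, $X$ is linearly normal if $n>2e$.
Peskine and Zak conjectured (see \cite{Kw}, \cite{DP}) that
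\begin{equation}\label{PZ}
H^i(\cI_X(k))=0\qquad\text{for } i\ge1,\ k\ge0,\ i+k<n/e .
\end{equation}
For $i=1$ this says that $X$ is $k$-normal if $n>(k+1)e$. Equality cannot be
allowed: the projected Severi varieties have $n=2e$ and are not linearly normal,
and the Palatini scroll in $\PP^5$ has $n=3e$ and is not $2$-normal. The equality
$n=(k+1)e$ means that finitely many $(k+2)$-secant lines are expected through a
general point. For the Palatini scroll these lines form the congruence from which
Fania and Mezzetti \cite{FM} recover the web of linear complexes defining it.

Most of the earlier work concerns codimension two, where for $N\ge6$ every $X$ is
the zero locus of a section of a bundle of rank two. Peternell, Le Potier and
Schneider \cite{PLS} and Ein \cite{E} proved $2$-normality for $N\ge10$. Ran
\cite{R2} proved $k$-normality for $N\ge 3k^2+2k+2$, and Alzati and Ottaviani
\cite{AO} found a bound linear in $k$. Brandigi \cite{Br} extended Ran's method to
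any codimension. She needs $n$ to be of order $ck^2$, and she assumes that
$(k+1)$-secant lines pass through a general point. For the zero locus of a section
of $E$ she deduces this from the assumption $c_c(E(-j))\neq0$, $j=1,\dots,k$.

Here we treat zero loci of any codimension, with the conjectured bound and with no
assumption on secant lines or Chern classes. What we use of the vector bundle is
the following property.

\medskip
\noindent (E)\quad {\it The normal bundle of $X$ is the restriction of a vector
bundle on the subscheme of $\PP^N$ defined by $\cI_X^2$.}
\medskip

\noindent It holds if $X$ is the zero scheme of a section of a bundle of rank $c$,
defined on $\PP^N$ or just on a neighbourhood of $X$.

\begin{theo}\label{main}
Assume that $X$ satisfies {\rm (E)}. Then for every $k\ge0$
$$H^i(\PP^N,\cI_X(k))=0\qquad\text{for}\quad 1\le i\le n-(k+1)e .$$
In particular \eqref{PZ} holds, and $X$ is $k$-normal if $n>(k+1)e$.
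\end{theo}

Indeed $i+k<n/e$ gives $n-(k+1)e>(i-1)e\ge i-1$. For $c\ge3$ and $i\ge2$ our range
is larger than the conjectured one, and for $k=0$ it is Barth's range.

The theorem is proved together with a description of the multisecant lines. Let
$S_l(X)$ be the closure of the union of the lines, not contained in $X$, which meet
$X$ in length at least $l$.

\begin{theo}\label{envelope}
Assume that $X$ satisfies {\rm (E)}, that $k\ge0$ and that $n>(k+1)e$. Let
$F_1,\dots,F_r$ be the elements of degree $\le k$ in a minimal system of
generators of the homogeneous ideal of $X$, and let $Y_k$ be the scheme that they
define. Then:
\begin{itemize}
\item[(i)] $dF_1,\dots,dF_r$ are independent at every point of $X$, and $Y_k$ is an
integral complete intersection of codimension $r$, smooth along $X$;
\item[(ii)] either $X=Y_k$, or $S_{k+1}(X)=Y_k$.
\end{itemize}
\end{theo}

Thus the $(k+1)$-secant lines fill up $\PP^N$ exactly when $X$ lies on no
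hypersurface of degree $k$. The model for this statement is Ran's theorem \cite{R1}
in codimension two. Complete intersections smooth along $X$ are also built one
equation at a time in the recent work of Fedorov \cite{Fe} on varieties of degree
less than their dimension.

We are not able to remove (E). So we do not settle \eqref{PZ} for arbitrary smooth
varieties of codimension at least three.

In \S3 we interpolate cohomology classes along $(k+1)$-secant lines and take a
trace. This reduces Theorem \ref{main} to Theorem \ref{envelope}. The main point is
then the existence of the secant lines. In \S4 we deduce from the vanishing in lower
degrees a vanishing theorem for all the exterior powers of the conormal bundle, in
positive twists. In \S5 we show that it is incompatible with a lack of secant lines.
The last section has applications to linear sections and to tangent hypersurfaces.

\section{Notations and Preliminaries}

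We write $\PP=\PP^N$ for the space of lines in a vector space $V$, $\GG$ for the
Grassmannian $\GG(1,N)$, $\iota:X\to\PP$ for the inclusion and $\cC=\cI_X/\cI_X^2$
for the conormal bundle. So $\cC(1)$ is a subbundle of $V^*\otimes\cO_X$. On a
variety mapping to $\PP$, twists are taken with the pull-back of $\cO_\PP(1)$. The
symbol $H^q$ denotes hypercohomology as well.

\begin{facts}\label{facts}\
\begin{itemize}
\item[(a)] (Kawamata--Viehweg, see \cite{KM}.) Let $W$ be smooth, irreducible and
projective, $\varphi:W\to\PP$ a morphism, and $A$ a nef line bundle with $A(1)$ big.
Then $H^j(W,A^{-1}(w))=0$ if $w<0$ and $j<\dim W$. Moreover
$R^i\varphi_*(\omega_W\otimes A)=0$ for $i>0$. Hence, by Serre duality,
$H^j(W,A^{-1}(w))=0$ for {\it all} $w$ if $j<\dim W-\dim\varphi(W)$.
\item[(b)] The pull-back by a surjective morphism of smooth projective varieties is
injective on the cohomology of a line bundle (\cite[Lemma 4.1.14]{La}).
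\item[(c)] (Le Potier--Sommese, see \cite[Prop.~1.7]{EL}.) If $E$ is globally
generated of rank $c$ and $A$ is an ample line bundle, then
$H^q(X,\omega_X\otimes\Wd^jE\otimes A)=0$ for $q>c-j$. For $E=\cC(1)^*$ this gives
$$H^q(X,(\Wd^j\cC)(w))=0\qquad\text{for } w<j,\ q<n-c+j .$$
\item[(d)] (Barth--Larsen, see \cite[\S3.2]{La}.) If $n\ge c+2$, then
$\operatorname{Pic}X$ is generated by $\cO_X(1)$.
\item[(e)] (Arinkin--C\u{a}ld\u{a}raru \cite{AC}.) If the normal bundle and a vector
bundle $M$ on $X$ both extend to the first infinitesimal neighbourhood, then
$L\iota^*\iota_*M\cong\bigoplus_l M\otimes\Wd^l\cC\,[l]$.
\end{itemize}
\end{facts}

We use (E) only through (e), with $M=\Wd^j\cC$. It shows that $\Wd^j\cC$ is a direct
summand of $L\iota^*\iota_*\Wd^j\cC$ and, for $j=0$, that the natural map
$L\iota^*\cI_X\to\cC$ has a section. For a zero locus both statements are immediate,
because the differentials of the Koszul complex vanish on $X$.

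\medskip
$\bullet$ Aligned points.
\medskip

Let $A_l$ be the set of $(L,x_1,\dots,x_l)$, where $L$ is a line and the $x_i$ are
points of $L$, such that the divisor $Z=x_1+\dots+x_l$ of $L$ is a subscheme of $X$.
Lines contained in $X$ are allowed. It is a projective scheme, locally defined by
$lc$ equations in a smooth variety of dimension $2N-2+l$. Hence all its components
have dimension at least $2N-2-le$. A morphism $B\to A_l$ gives a $\PP^1$-bundle
$\pi:U_B\to B$ with sections $x_i$, and a map $U_B\to\PP$ which sends the divisor
$Z=\sum x_i$ into $X$.

Let $\Lambda$ be a point or a line disjoint from $X$. We denote by $A_l(\Lambda)$ the
scheme of $(p,L,x_1,\dots,x_l)$ with $(L,x_1,\dots,x_l)\in A_l$ and
$p\in\Lambda\cap L$. In the same way, its components have dimension at least
\begin{equation}\label{dim}
\dim\Lambda+N-1-le .
\end{equation}
Each map $(p,x_i):A_l(\Lambda)\to\Lambda\times X$ is finite. If $p\notin X$, then
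$A_l(p)\ne\emptyset$ if and only if $p\in S_l(X)$.

Let $W$ be a variety mapping to $A_l(\Lambda)$. On $U_W$ the bundle $\cO(l)(-Z)$ is
trivial on the fibres, and the section $p$ does not meet $Z$. So
$\cO(l)(-Z)=\pi^*p^*\cO(l)$. The pull-back of $\cI_X$ maps to $\cO(-Z)$, and by
restricting to $x_1$ we get the {\it residual map}
\begin{equation}\label{res}
v:x_1^*\cC(l)\longrightarrow p^*\cO(l).
\end{equation}
If $v$ vanishes at a point, then $Z+x_1\subset X$, so that $p\in S_{l+1}(X)$. If $F$
is a form vanishing on $X$, then
\begin{equation}\label{vdF}
v(dF)=0\ \text{ if }\deg F<l,\qquad v(dF)=F(p)\ \text{ if }\deg F=l .
\end{equation}

\medskip
$\bullet$ Sheaves with little cohomology in low twists.

\begin{definition}
A coherent sheaf $\cG$ on $\PP$ has {\it type} $(a,\lambda)$ if $H^q(\cG(w))=0$
whenever $q<N-a$ and $q+w<\lambda$. The type of a sheaf on $X$ is that of its direct
image on $\PP$.
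\end{definition}

Part (i) of the next proposition is a variant of the bounds for the cohomology of
tensor products given by Eisenbud and Schreyer \cite{ES}.

\begin{prop}\label{type}
Let $\cG$ have type $(a,\lambda)$.
\begin{itemize}
\item[(i)] If $\cG'$ has type $(a',\lambda')$, then $H^q(\cG\otimes^L\cG'(w))=0$ for
$q<N-a-a'$ and $q+w<\lambda+\lambda'$.
\item[(ii)] Let $W,\varphi,A$ be as in \ref{facts}(a). Then
$H^q(W,L\varphi^*\cG\otimes A^{-1}(w))=0$ for $q<\dim W-a$ and $q+w<\lambda$. If
$H^0(A^{-1})=0$, the same holds for $q+w=\lambda$.
\end{itemize}
\end{prop}

\begin{proof}
Put $t=\lambda-N+a$. By Beilinson's theorem \cite{Be}, applied to $\cG(t)$, the sheaf
$\cG$ is quasi-isomorphic to a complex with terms
$$\cG^i=\bigoplus_{j=0}^N H^{i+j}\bigl(\cG(t)\otimes\Omega^j_\PP(j)\bigr)
\otimes\cO(-t-j).$$
The resolution
$0\to\Omega^j_\PP(j)\to\Wd^jV^*\otimes\cO\to\Wd^{j-1}V^*\otimes\cO(1)\to\cdots$
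shows that the groups with $i+j<N-a$ vanish. Therefore a summand $\cO(-d)$ of $\cG^i$
has $i\ge-a$ and $d+i\ge\lambda$.

For (ii) it suffices to show that $H^{q-i}(W,A^{-1}(w-d))=0$ for these summands. We
may assume $0\le q-i<\dim W$, and we have $w-d\le(q+w-\lambda)-(q-i)$. If $w-d<0$ we
apply \ref{facts}(a). Otherwise $q+w=\lambda$, $q=i$, and the group is $H^0(A^{-1})$.
For (i) we make the same computation on $\PP$ with the tensor product of the two
complexes.
\end{proof}

\section{Secant lines and cohomology}

Condition (E) plays no role in this section. Multisecant lines were used to extend
sections of $\cO_X(k)$ in \cite{R2}, \cite{Br} and \cite{DMS}. By taking a trace we
need no connectedness of the family of secants through a point, and we reach the
higher cohomology too.

\begin{prop}\label{trace}
Let $k\ge0$. Assume that $S_{k+1}(X)=Y$, where $Y\supsetneq X$ is an integral complete
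intersection, possibly $\PP$ itself, which is smooth along $X$. Then
$H^i(\cI_X(k))=0$ for $1\le i\le n-(k+1)e$.
\end{prop}

Fix $q$ with $0\le q<n-(k+1)e$ and a class $\beta\in H^q(X,\cO(k))$. Given
$B\to A_{k+1}$, the bundle $\cO(k)(-Z)$ on $U_B$ has degree $-1$ on the fibres, so it
has no cohomology. Hence there is a unique class
$$\tilde\beta\in H^q(U_B,\cO(k))$$
which agrees with $\beta$ on $Z$. It is compatible with base change. The following
claim says that it agrees with $\beta$ at any further point of $X$ on the lines.

\begin{claim}\label{extra}
Let $B$ be smooth, irreducible and projective, with a morphism to $A_{k+2}$. Define
$\tilde\beta$ by means of $Z=x_1+\dots+x_{k+1}$, and put $x=x_{k+2}$. Then
$\tilde\beta|_x=x^*\beta$.
\end{claim}

\begin{proof}[Proof (of Claim)]
If all the lines of $B$ lie in $X$, then $\tilde\beta$ is the pull-back of $\beta$, by
uniqueness. Otherwise $B$ maps to a component $\Sigma$ of $A_{k+2}$ whose general line
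is not in $X$. Some smooth projective variety dominating $B$ maps to a resolution of
$\Sigma$. By \ref{facts}(b) we may thus assume that $B$ is this resolution. Then
$B\to\GG$ is generically finite onto its image, and
$$\dim B\ge 2N-2-(k+2)e=N-1+n-(k+1)e\ge N+q .$$

On $Z+x$ the class $\beta-\tilde\beta$ restricts to zero on $Z$, so it comes from
$H^q(\cO(k)(-Z)|_x)$. It is enough to prove that the natural map
\begin{equation}\label{zero}
H^q(\cO(k)(-Z)|_x)\longrightarrow H^q(\cO(k)|_x)
\end{equation}
is zero. Let $T_\pi=\cO(2)\otimes\cO_\GG(-1)$ be the relative tangent bundle of $U_B$.
The bundle $T_\pi(-x)$ is trivial on $x$. The bundle $\cO(k)(-Z)\otimes T_\pi(-x)$ is
trivial on the fibres, so its cohomology restricts isomorphically to $x$. Hence
\eqref{zero} factors through $H^q(U_B,\cO(k)\otimes T_\pi(-x))$. This group lies, in an
exact sequence, between
$$H^{q-1}\bigl(B,x^*\cO(k+2)\otimes\cO_\GG(-1)\bigr)\quad\text{and}\quad
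H^q\bigl(U_B,\cO(k+2)\otimes\cO_\GG(-1)\bigr).$$
Both vanish by the last part of \ref{facts}(a) with $A=\cO_\GG(1)$. Indeed $B$ and
$U_B$ are generically finite onto their images in $\GG\times\PP$, and we have
$q-1<\dim B-N$ and $q<\dim U_B-N$.
\end{proof}

\begin{proof}[Proof (of Proposition)]
Since $Y$ is a complete intersection, it suffices to show that $\beta$ comes from
$H^q(Y,\cO(k))$. Let $Y^0$ be the smooth locus of $Y$. The singular locus misses $X$,
so its dimension is at most $e$ and its codimension in $Y$ is at least
$n+1-e\ge q+2$. As $Y$ is Cohen--Macaulay, $H^q(Y,\cO(k))=H^q(Y^0,\cO(k))$.

Take a component of $A_{k+1}$ whose lines sweep out $Y$. Cutting it with general
hyperplanes and resolving, we get a smooth $B\to A_{k+1}$ such that $U_B\to Y$ is
surjective and generically finite, of degree $m$ say. Take a component of the $m$-fold
fibre product of $U_B$ over $Y$ which dominates $Y$ and is not contained in a diagonal.
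Its stabilizer $\Gamma$ in the symmetric group is its Galois group over $Y$. Let
$g:\hat Y\to Y$ be a $\Gamma$-equivariant resolution of it. The projections
$s_1,\dots,s_m:\hat Y\to U_B$ are permuted by $\Gamma$, so
$$\gamma=\sum s_i^*\tilde\beta\in H^q(\hat Y,\cO(k))$$
is invariant. The quotient $\hat Y/\Gamma$ has rational singularities and is birational
to $Y$. Hence over $Y^0$ we have $\gamma=g^*\gamma_0$ with
$\gamma_0\in H^q(Y^0,\cO(k))$.

Choose a smooth irreducible projective $W\to\hat Y$ whose image in $Y$ is $X$, and call
$y:W\to X$ the induced map. Each $s_i$ gives a morphism $W\to B$ and a section of $U_W$
lying over $y$. We assert that $s_i^*\tilde\beta=y^*\beta$ on $W$. If this section is
one of the $x_j$, that is the definition of $\tilde\beta$. If not, it differs from all
of them at the general point of $W$. It then defines together with them a morphism
$W\to A_{k+2}$, and Claim \ref{extra} applies. Therefore
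$y^*(\gamma_0|_X)=m\,y^*\beta$, and $\gamma_0|_X=m\beta$ by \ref{facts}(b).
\end{proof}

\section{Equations of low degree and the conormal bundle}

We prove Theorems \ref{main} and \ref{envelope} by induction on $k$. They are clear if
$X$ is a complete intersection of hypersurfaces of degree $\le k$. So in this section
and in the next we make the following assumptions.

\medskip
\noindent $(*)$\quad {\it $X$ satisfies {\rm (E)}, $k\ge1$, and $n=(k+1)e+1+\nu$ with
$\nu\ge0$. Both theorems hold for $X$ for all smaller values of $k$. The variety $X$
is not a complete intersection of hypersurfaces of degree $\le k$.}
\medskip

In particular $S_k(X)=Y_{k-1}$. We put $Y=Y_k$, $d_a=\deg F_a$ and
$\sigma=d_1+\dots+d_r$. By \eqref{dim}, for $p\in Y_{k-1}\setminus X$ the scheme
$A_k(p)$ is not empty and its components have dimension at least
\begin{equation}\label{dimW}
N-1-ke=2c-1+\nu .
\end{equation}

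\begin{claim}\label{indep}
Theorem \ref{envelope}(i) holds, and $r\le e$.
\end{claim}

\begin{proof}
Let $F$ be a nonzero linear combination of the $F_a$ of degree $k$. Let $D\subset X$ be
the locus where $dF$ is in the span of the $dF_a$ with $d_a<k$. The latter are
everywhere independent by induction, so we have to show that $D$ is empty. If it is
not, then $\dim D\ge n-c$.

The form $F$ does not vanish on $Y_{k-1}$. Pick $p\in Y_{k-1}$ with $F(p)\ne0$. By
\eqref{dimW} the lines of $A_k(p)$ fill a cone of dimension at least $2c$, and this
cone meets $D$. On each of these lines $F$ vanishes only on $Z$. So, after reordering,
there is a point of $A_k(p)$ with $x_1\in D$. This contradicts \eqref{vdF}.

Hence $r\le c$, and $Y$ is smooth of codimension $r$ along $X$. Every component of $Y$
meets $X$, because $n\ge c$. So $Y$ is an irreducible and generically reduced complete
intersection, hence it is integral. If $r=c$, then $X=Y$, against $(*)$.
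\end{proof}

Thus $\cF=\bigoplus\cO_X(-d_a)$ is a subbundle of $\cC$. We put
$$\cQ=\cC/\cF,\qquad \cJ=\cI_X/\cI_Y ,$$
so that $\cQ=\iota^*\cJ$ is a vector bundle of rank $c-r$.

\begin{claim}\label{J}
The sheaf $\cJ$ has type $(e,k+1)$, and $\cQ$ is a direct summand of $L\iota^*\cJ$.
\end{claim}

\begin{proof}
Let $q\le n$ and $q+w\le k$. As $Y$ is a complete intersection of dimension at least
$n+1$, we have $H^{q+1}(\cI_Y(w))=0$. For $q=0$ we have
$H^0(\cI_Y(w))=H^0(\cI_X(w))$. For $q\ge1$ we have $H^q(\cI_X(w))=0$: if $w<0$ this is
Kodaira vanishing, and if $w\ge0$ it holds by induction, since
$q\le k-w\le n-(w+1)e$. So $H^q(\cJ(w))=0$.

Consider the composition $\cC\to L\iota^*\cI_X\to L\iota^*\cJ$, where the first map is
the section given by (E). Its restriction to $\cF$ is zero, because
$H^0(X,L\iota^*\cJ(d_a))=0$ by Proposition \ref{type}(ii). So it factors through a map
$\cQ\to L\iota^*\cJ$, which is a section of the natural map $L\iota^*\cJ\to\cQ$.
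\end{proof}

Multiplying $b$ copies of $\cJ$ would give the bound $b(k+1)$ on $q+w$ only for
$q<N-be$, which is of no use when $b$ is large. We multiply by one copy at a time
instead, and at each step we recover the lost range of $q$ from \ref{facts}(c). Put
$$\epsilon=1\ \text{ if } r=\nu=0,\qquad \epsilon=0\ \text{ otherwise.}$$

\begin{prop}\label{wedge}
For $0\le b\le c-r$, the bundle $\Wd^b\cQ$ has type
$$(2c-r-b,\ b(k+1)-\epsilon),$$
and $\Wd^{r+b}\cC$ has type $(2c-r-b,\ \sigma+b(k+1)-\epsilon)$.
\end{prop}

\begin{proof}
The bundle $\Wd^{r+b}\cC$ has a filtration with quotients
\begin{equation}\label{filt}
\Wd^{r-t}\cF\otimes\Wd^{b+t}\cQ,\qquad 0\le t\le r .
\end{equation}
Since $d_a\le k$, the second statement follows from the first.

Consider the triples $(b,q,w)$ such that
$$q<n-c+r+b,\qquad H^q(X,(\Wd^b\cQ)(w))\ne0,$$
and call $b(k+1)-q-w$ the {\it defect} of the triple. We have to show that all defects
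are at most $\epsilon$. Since $q<n$, they are bounded above, by Serre duality and Serre
vanishing. Suppose that the maximal defect $\delta$ is larger than $\epsilon$, and
choose a triple of defect $\delta$ with $b$ minimal. By Kodaira vanishing, $b\ge1$.

\smallskip
{\it A lower bound for $q$.} By the choice of $b$, the bundle $\Wd^{b-1}\cQ$ has type
$$(2c-r-b+1,\ (b-1)(k+1)-\delta+1).$$
Now $\Wd^b\cQ$ is a direct summand of $\Wd^{b-1}\cQ\otimes\cQ$. By Claim \ref{J} and
the projection formula, $\iota_*\Wd^b\cQ$ is then a direct summand of
$\iota_*\Wd^{b-1}\cQ\otimes^L\cJ$. We have $q+w<b(k+1)-\delta+1$, so Proposition
\ref{type}(i) forces
\begin{equation}\label{qlow}
q\ge N-(2c-r-b+1)-e=n-2c+r+b .
\end{equation}

{\it A lower bound for $w$.} The product with the canonical section of
$\cF\otimes\cF^*$ gives a complex
$$0\to(\Wd^b\cQ)(-\sigma)\to\Wd^{r+b}\cC\to\Wd^{r+b+1}\cC\otimes\cF^*
\to\Wd^{r+b+2}\cC\otimes S^2\cF^*\to\cdots$$
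It is exact, because locally $\cC=\cF\oplus\cQ$ and the only cohomology of the Koszul
complex $\Wd^\bullet\cF\otimes S^\bullet\cF^*$ is $\Wd^r\cF$. Hence there are $l\ge0$
and $u\le lk$ such that
$$H^{q-l}(X,(\Wd^{r+b+l}\cC)(w+\sigma+u))\neq0 .$$
By \eqref{filt} we get a triple $(b+l+t,\,q-l,\,w')$ with $t\ge0$ and
$w'\le w+(l+t)k$. Its defect is at least $\delta+2l+t$, so $l=0$. Thus
$H^q((\Wd^{r+b}\cC)(w+\sigma))\ne0$, and \ref{facts}(c) gives
\begin{equation}\label{wlow}
w\ge r+b-\sigma\ge r+b-rk .
\end{equation}

From \eqref{qlow}, \eqref{wlow} and $n=(k+1)e+1+\nu$ we obtain
$$\delta\le(k-1)(b+r-e)+1-r-\nu .$$
If $k=1$ or $b+r\le e$, this gives $\delta\le\epsilon$, a contradiction.

There remains the case $k\ge2$, $b=c-r$. Then $n\ge c+2$, and $\Wd^b\cQ=\cO_X(-w_0)$
for some $w_0$, by \ref{facts}(d). By \eqref{qlow} we have $0<q<n$, so $w\ge w_0$ by
Kodaira vanishing. But then the triple $(b,0,w_0)$ has defect larger than $\delta$,
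which is again a contradiction.
\end{proof}

\section{The variety of $(k+1)$-secant lines}

\begin{prop}\label{fill}
Under the assumptions $(*)$ we have $S_{k+1}(X)=Y$.
\end{prop}

Put $S=S_{k+1}(X)$. By B\'ezout's theorem $S\subset Y$. If $S\ne Y$, one of the
following situations occurs:
\begin{itemize}
\item[$\alpha$)] $\epsilon=0$;
\item[$\beta$)] $\epsilon=1$, so that $Y=\PP$, and $S$ is empty or has codimension at
least two;
\item[$\gamma$)] $\epsilon=1$, and some component of $S$ is a hypersurface.
\end{itemize}
We exclude them in turn.

\begin{claim}
Case $\alpha$) is impossible.
\end{claim}

\begin{proof}
Pick $p\in Y\setminus(X\cup S)$, and let $W$ be a resolution of a component of
$A_k(p)$, mapped to $X$ by $x_1$. By \eqref{dimW}, $\dim W\ge2c-1+\nu\ge 2c-r$. As
$p\notin S$, the residual map $v:\cC(k)\to\cO$ is surjective on $W$. Its Koszul complex
is therefore exact. After a twist it reads
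$$\cdots\to(\Wd^{r+2}\cC)(\sigma+2k)\to(\Wd^{r+1}\cC)(\sigma+k)
\to(\Wd^{r}\cC)(\sigma)\to\cdots$$
The section $dF_1\wedge\dots\wedge dF_r$ of $(\Wd^r\cC)(\sigma)$, which is $1$ if
$r=0$, is not zero by Claim \ref{indep}. It is a cycle by \eqref{vdF}, since $p\in Y$.
The sheaf of cycles is resolved by the terms on its left. Hence for some $b\ge1$
$$H^{b-1}\bigl(W,(\Wd^{r+b}\cC)(\sigma+bk)\bigr)\neq0 .$$
By (E), this group is a direct summand of the corresponding group for the derived
pull-back of $\iota_*\Wd^{r+b}\cC$. The latter vanishes by Propositions \ref{wedge} and
\ref{type}(ii), because
$$b-1<\dim W-(2c-r-b),\qquad (b-1)+\sigma+bk<\sigma+b(k+1).\qedhere$$
\end{proof}

When $\epsilon=1$, both inequalities needed in this proof fail by one. We gain what is
missing by letting $p$ move.

\begin{claim}
Case $\beta$) is impossible.
\end{claim}

\begin{proof}
Let $\Lambda$ be a line disjoint from $X\cup S$. Since $S_k(X)=\PP$, some component of
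$A_k(\Lambda)$ dominates $\Lambda$. Let $W$ be a resolution of it. By \eqref{dim},
$\dim W\ge2c$. Put $A=p^*\cO(k)$, and take twists by means of $x_1$. For $b\ge1$ the
bundle $A^b$ is nef, $A^b(1)$ is big and $H^0(A^{-b})=0$.

The residual map $\cC(k)\otimes A^{-1}\to\cO$ is surjective. As before, its Koszul
complex gives
$$H^{b-1}\bigl(W,(\Wd^b\cC)(bk)\otimes A^{-b}\bigr)\ne0$$
for some $b\ge1$. But $\Wd^b\cC$ has type $(2c-b,\,b(k+1)-1)$. We have
$b-1<\dim W-(2c-b)$ and $(b-1)+bk=b(k+1)-1$. So the group vanishes, by (E) and the last
sentence of Proposition \ref{type}(ii).
\end{proof}

In the last case an argument in the style of Terracini's lemma gives a section of the
conormal bundle in too low a twist.

\begin{claim}
Case $\gamma$) is impossible.
\end{claim}

\begin{proof}
Let $\Sigma$ be a component of $A_{k+1}$ whose lines sweep out a hypersurface
$S_0\subset S$, with reduced equation $\Phi$. Fix a general $p\in S_0$, and let $T$ be
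a resolution of a component of the set of elements of $\Sigma$ whose line contains $p$.
Then
$$\dim T\ge\dim\Sigma+1-(N-1)\ge N-(k+1)e>e .$$
Here $\cJ=\cI_X$ and $\cQ=\cC$. So Claim \ref{J} and Proposition \ref{type}(ii) give
\begin{equation}\label{nosec}
H^0(T,x_j^*\cC(w))=0\qquad\text{for } w\le k,\ j=1,\dots,k+1 .
\end{equation}

Regard $p$ as a vector and write $V=\CC p\oplus V_0$. A line of $T$ is parametrized as
$tp+y$ with $y\in V_0$, and $Z$ has equation $h=\prod_{i=1}^{k+1}(t-t_i)$. We say that
$\xi\in V^*[t]$ is {\it conormal} if its class modulo $h$ lies in the subbundle
$\cC(1)|_Z$ of $V^*\otimes\cO_Z$.

\smallskip
{\it Step 1. At a general point of $T$ there is a nonzero conormal $\xi$, of degree at
most $k-1$, which is proportional to $d\Phi(tp+y)$.}

Let $g=(g_1,\dots,g_c)$ be local equations of the affine cone over $X$ near the points
$t_ip+y$, and write $g(tp+y)=hG$. For $(p',y',t_i')\in V\times V\times\CC^{k+1}$ close
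to $(p,y,t_i)$, let $\Psi$ be the remainder of $g(tp'+y')$ modulo $\prod(t-t_i')$. The
zeros of $\Psi$ are the parametrized $(k+1)$-secants. The differential of $\Psi$ at
$(p,y,t_i)$ is
$$\dot\Psi\equiv dg(tp+y)(t\dot p+\dot y)+G\sum_i\dot t_i\,\frac{h}{t-t_i}
\pmod h .$$
Its restriction to $\dot p=0$ is not onto $(\CC[t]/h)^c$. Otherwise, by the implicit
function theorem, $S$ would contain a neighbourhood of $p$. So there is a nonzero
$\mu\in(\CC[t]/h)^c$ such that the sum of the residues of $(\mu\cdot\dot\Psi)\,dt/h$ is
zero whenever $\dot p=0$.

Let $\xi$ be the representative of degree $\le k$ of $\mu\cdot dg(tp+y)$. It is
conormal, and it is not zero because $X$ is smooth. Varying $\dot y$, we see that its
coefficient of $t^k$ vanishes. Varying $\dot t_i$, we see that $\mu\cdot G$ vanishes at
$t_i$. Hence for all tangent vectors
$$\mu\cdot\dot\Psi\equiv\xi(t)(t\dot p+\dot y)\pmod h .$$
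The right hand side has degree at most $k<\deg h$. So it is identically zero for every
vector tangent to the family of parametrized lines of $\Sigma$. For general $t$, by
generic smoothness, the corresponding vectors $t\dot p+\dot y$ span the tangent space at
$tp+y$ to the cone over $S_0$. So $\xi(t)$ is proportional to $d\Phi(tp+y)$.

\smallskip
{\it Step 2. One can choose $\xi$ regular on $T$.}

The ring $R=\bigoplus_{j\ge0}H^0(T,\cO(j))$ is a normal graded domain. It contains the
$t_i$ and the coordinates of $y$ in degree one. Let $K$ be its field of fractions, and
give $t$ degree one. The conditions of Step 1 are linear in $\xi$, so they have a
nonzero solution over $K$.

Write $d\Phi(tp+y)=f_1\xi_0$, where $f_1\in K[t]$ is the monic greatest common divisor
of the entries. The polynomials $f$ such that $f\xi_0$ is conormal form an ideal
containing $h$. Let $f_2$ be its monic generator. Then $\xi=f_2\xi_0$ is conormal, of
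degree $m\le k-1$.

The leading coefficient of $d\Phi(tp+y)$ is the nonzero constant vector $d\Phi(p)$. So
$f_1$, like $f_2$, divides a monic homogeneous element of $R[t]$. Since $R$ is normal,
$f_1$ and $f_2$ belong to $R[t]$ and are homogeneous. Hence $\xi\in V^*\otimes R[t]$ is
homogeneous of degree $m$.

\smallskip
{\it Step 3.} Since $m<\deg h$, we can write $\xi=(t-t_1)\cdots(t-t_{j-1})\,\xi'$ with
$1\le j\le k$ and $\xi'(t_j)\ne0$. The image of $\xi$ in the vector bundle
$(V^*\otimes\cO_X)/\cC(1)$ vanishes on the divisor $x_1+\dots+x_j$. So the image of
$\xi'$ vanishes on $x_j$. Therefore $\xi'(t_j)$ is a nonzero section of
$x_j^*\cC(m-j+2)$ on $T$. As $m-j+2\le k$, this contradicts \eqref{nosec}.
\end{proof}

The three Claims prove Proposition \ref{fill}.

\begin{proof}[Proof (of Theorems \ref{main} and \ref{envelope})]
We may assume $n>(k+1)e$, and that $X$ is not a complete intersection of hypersurfaces
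of degree $\le k$. For $k=0$ Theorem \ref{envelope} is trivial, since
$Y_0=S_1(X)=\PP$. For $k\ge1$ the assumptions $(*)$ hold by induction, and Theorem
\ref{envelope} is given by Claim \ref{indep} and Proposition \ref{fill}. In both cases
Theorem \ref{main} for this value of $k$ follows from Proposition \ref{trace}.
\end{proof}

\section{Linear sections and tangent hypersurfaces}

Claim \ref{J} is now available whenever $X$ satisfies (E), $k\ge1$ and $n>(k+1)e$. (If
$X=Y_k$ it holds trivially, as $\cJ=0$.) By Proposition \ref{type}(ii) it can be
restricted to any subvariety of dimension at least $c$. Our first application is a
lifting theorem in which the section need not be general, and may be a finite scheme.

\begin{cor}
Assume {\rm (E)}, $k\ge 1$ and $n>(k+1)e$. Let $\Pi$ be a linear space of dimension at
least $c$ which meets $X$ in the expected dimension. Then every form of degree $k$ on
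$\Pi$ which vanishes on the scheme $X\cap\Pi$ is the restriction of a form vanishing
on $X$.
\end{cor}

\begin{proof}
Let $\varphi:\Pi\to\PP$ be the inclusion. Local equations of $X$ form a regular sequence
on $\Pi$, so $L\varphi^*\cI_X$ is the ideal sheaf of $X\cap\Pi$ in $\Pi$. We have
$H^0(L\varphi^*\cJ(k))=0$, so the given form comes from $H^0(L\varphi^*\cI_Y(k))$. The
Koszul resolution of $\cI_Y$ has length $r-1<\dim\Pi$. Hence this group is a quotient of
$\bigoplus H^0(\cO_\Pi(k-d_a))$, and the form is a combination of the $F_a$.
\end{proof}

For $k=1$ the second application is Zak's theorem on tangencies for hyperplanes
\cite{Z}.

\begin{cor}
Assume {\rm (E)}, $k\ge1$ and $n>(k+1)e$, and that $X$ lies on no hypersurface of degree
$k$. Let $D$ be a hypersurface of degree $k$. Then every component of
$\operatorname{Sing}(X\cap D)$ of dimension at least $c$ is contained in
$\operatorname{Sing}D$.
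\end{cor}

\begin{proof}
Let $T$ be a resolution of such a component. The differential of the equation of $D$ is
a section of $\cC(k)$ on $T$. Since $\cC=\cQ$ and $\dim T>e$, it is zero by Claim
\ref{J} and Proposition \ref{type}(ii).
\end{proof}

\end{document}
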